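\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Giroux Torsion and Planar Open Books}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a contact $3$-manifold with Giroux torsion at least two along a separating torus is supported by a planar open book. Nothing is assumed about the two sides of the torus, and the contact structure may be universally tight. We give two applications. First, a rational homology sphere carries only finitely many non-planar contact structures up to contactomorphism. Second, there is a universally tight contact manifold whose connected sum with every contact $3$-manifold is planar. The main tool is a move on open books which trades the strands of a closed braid for binding components without changing the genus of the page.
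\end{abstract}

\maketitle

\section{Introduction}

By Giroux's work \cite{G}, every contact structure on a closed $3$-manifold is supported by an open book. The least genus of a page is the support genus of Etnyre and Ozbagci \cite{EO}, and a contact structure is \emph{planar} if this genus is zero. Much of what is known about planarity takes the form of obstructions. Etnyre \cite{E} showed that symplectic fillings of planar contact manifolds are negative definite. Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS} showed that their contact invariants are divisible by every power of $U$, and Karakurt \cite{K} turned this into a combinatorial test for a class of plumbed manifolds. Niederkr\"uger and Wendl \cite{NW} showed that a weakly fillable planar contact manifold is Stein fillable. In the other direction, the basic general criterion is the following.

\begin{theo}[Etnyre \cite{E}]\label{etn}
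Every overtwisted contact structure on a closed $3$-manifold is planar.
\end{theo}

The proof depends on Eliashberg's $h$-principle, so it says nothing about tight structures. These have been shown to be planar one family at a time, from surgery diagrams or classification results. The purpose of this paper is to prove a criterion which is local, like overtwistedness, and which applies to tight structures.

Closed contact manifolds will be connected and cooriented. Let $T^2=\mathbb{R}^2/\mathbb{Z}^2$ and
\begin{equation}\label{zeta}
\zeta=\ker(\cos z\,dx_2-\sin z\,dx_1)\quad\text{on }T^2\times\mathbb{R}.
\end{equation}
A contact manifold has \emph{Giroux torsion at least $n$} along a torus if $(T^2\times[0,2\pi n],\zeta)$ embeds in it with $T^2\times\{0\}$ isotopic to that torus.

\begin{theo}\label{main}
Let $(Y,\xi)$ be a closed contact $3$-manifold with Giroux torsion at least $2$ along a separating torus. Then $\xi$ is supported by a planar open book.
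\end{theo}

Such manifolds have vanishing contact invariant \cite{GHV} and no weak filling \cite{GH}, so the obstructions above do not apply to them. The theorem shows that no other obstruction can apply either. Combining it with the finiteness theorem of Colin, Giroux and Honda \cite{CGH}, we find that non-planarity is a finite phenomenon.

\begin{theo}\label{finite}
A rational homology $3$-sphere carries only finitely many non-planar contact structures up to contactomorphism. The same holds for every closed oriented $3$-manifold in which all embedded tori separate.
\end{theo}

This covers the boundary of every negative definite plumbing tree of spheres, with any number of bad vertices. If the manifold is irreducible and toroidal, it carries infinitely many universally tight contact structures \cite{C2,HKM}, and we conclude that all but finitely many of them are planar.

The second application concerns connected sums. Orbegozo Rodriguez and Stenhede \cite{OrS} recently proved that the support genus of a connected sum is at most the larger of the support genera of the summands. There is no bound in the opposite direction, even among tight manifolds.

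\begin{theo}\label{sum}
There is a closed universally tight contact $3$-manifold $(Y_0,\xi_0)$ such that $(Y,\xi)\#(Y_0,\xi_0)$ is planar for every closed contact $3$-manifold $(Y,\xi)$. In particular, every closed tight contact $3$-manifold is a summand of a tight planar one.
\end{theo}

\begin{rem}
The separation hypothesis cannot be removed from Theorems \ref{main} and \ref{finite}; see Example \ref{torus}. Our argument does not decide whether torsion at least $1$ is enough in Theorem \ref{main}.
\end{rem}

Call a transverse knot a \emph{section} of a supporting open book if it is positively transverse to the pages and meets each page once. Theorem \ref{main} follows by applying the next result on each side of the torus.

\begin{theo}\label{lutz}
Perform a full Lutz twist along any transverse knot in any closed contact $3$-manifold. Then the core of the Lutz tube is a section of a planar open book supporting the resulting contact structure.
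\end{theo}

The complement of the core can be tight, so the $h$-principle is not available here. We use the first half of the twist to present the complement by surgery on a closed braid in a solid torus. We use the second half to reduce each component of this braid to one strand.

Several ingredients come from earlier work. Open books on thickened tori were built by Van Horn-Morris \cite{VHM}, and Giroux torsion was studied through sums of open books by Wendl \cite{W}. The relation between capping off and transverse surgery is due to Baldwin--Etnyre \cite{BE} and Conway \cite{Co}. Adding Dehn twists until the monodromy becomes standard is a device from the construction of symplectic caps; compare \cite{EH}. Producing crossings by planar stabilizations is in the spirit of Onaran \cite{On}. The new step is Proposition \ref{strands}, which rests on Lemma \ref{transfer}.

The paper is arranged as follows. Section \ref{braids} recalls braids in open books and proves the transfer lemma. Section \ref{toric} describes the toric models. In Section \ref{reduce} we carry out the reduction of strands. Theorems \ref{lutz} and \ref{main} are proved in Section \ref{proofs}. Section \ref{apps} contains examples and the proofs of Theorems \ref{finite} and \ref{sum}.

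\section{Open books and braids}\label{braids}

A \emph{pointed open book} $(S,P,\varphi)$ consists of a compact connected oriented surface $S$ with boundary, a finite set $P$ of interior points, and a mapping class $\varphi$ which preserves $P$ and is the identity near $\partial S$. The points of $P$ sweep out a \emph{braid}, that is, a link positively transverse to the pages. There is a supported contact structure for which the braid is a transverse link, and any two are joined by a path of such structures. So the contact manifold, the binding and the braid are together determined up to contactomorphism.

We write $t_\gamma$ for the right-handed Dehn twist about $\gamma$. \emph{Products of mapping classes are read from left to right.} Thus $t_\gamma h=h\,t_{h(\gamma)}$. A positive half twist turns counterclockwise.

Two pointed open books are \emph{equivalent} if there is a contactomorphism carrying one braid to the other. The following moves are equivalences; see \cite{P} and \cite[Section 2]{BVV}.

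\begin{itemize}
\item[(M1)] Conjugate $\varphi$. In particular, permute a product cyclically.
\item[(M2)] (Positive stabilization.) Attach a $1$-handle to $S$ and multiply $\varphi$ by $t_\gamma$, where $\gamma$ misses $P$ and crosses the cocore once.
\item[(M3)] (Positive Markov move.) Take an arc from $\partial S$ to an interior point $r$, missing $P$, near which $\varphi$ is the identity. Add $r$ to $P$. Multiply $\varphi$ by the positive half twist along an arc which joins $r$ to a point of $P$ and meets the first arc only at $r$.
\end{itemize}

By (M1), the new factor may be inserted at any place in a product whose factors are all the identity near the handle or the first arc. We also need the transverse Alexander theorem.

\begin{theo}[Pavelescu \cite{P}]\label{alex}
Every transverse link is transversely isotopic to a braid in any given supporting open book. Components which are already sections may be kept sections.
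\end{theo}

The second sentence comes from the proof in \cite{P}. That proof uses isotopies which preserve the pages, and the only arcs it pushes across the binding are those not already positively transverse to the pages.

The next lemma passes a marked point from one Dehn twist to another. Let $\eta\subset S\setminus P$ be a properly embedded arc. Let $\alpha,\alpha'\subset S\setminus P$ be disjoint simple closed curves, each crossing $\eta$ once. Take a point $o\in\eta$ between the two crossings and an arc $a$ from $o$ to a point $p\in P$, otherwise disjoint from $\eta\cup\alpha\cup\alpha'\cup P$. Let $\alpha_p$ be obtained from $\alpha$ by a finger move which runs beside $\eta$, then beside $a$, and passes over $p$. Define $\alpha'_p$ in the same way.

\begin{lemm}\label{transfer}
If $\rho$ is the identity near $\eta$, then $(S,P,t_{\alpha_p}t_{\alpha'}\rho)$ and $(S,P,t_\alpha t_{\alpha'_p}\rho)$ are equivalent.
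\end{lemm}

\begin{proof}
The statement is symmetric in $\alpha$ and $\alpha'$. So we may draw $\eta$ vertically, with $\alpha$ below $o$, with $\alpha'$ above $o$, and with $a$ going left from $o$ to $p$.

Apply (M3) to the first monodromy with a point $r$ on $\eta$ near its top end. Use the arc which follows $\eta$ down to $o$ and then follows $a$, and insert the half twist just before $\rho$. Now conjugate by sliding $r$ down $\eta$ to $o$. This does not affect $\rho$ or $\alpha_p$, and the monodromy becomes
$$t_{\alpha_p}\,t_{\alpha'_r}\,s\,\rho .$$
Here $s$ is the positive half twist along $a$, and $\alpha'_r$ is $\alpha'$ with a finger pushed down $\eta$ over $r$. Let $\alpha_r$ be $\alpha$ with a finger pushed up $\eta$ over $r$.

Under $s$ the point $p$ passes below $a$ and the point $r$ passes above it. Hence $s(\alpha_p)=\alpha_r$ and $s(\alpha'_r)=\alpha'_p$, and the monodromy equals
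$$s\,t_{\alpha_r}\,t_{\alpha'_p}\,\rho .$$
Slide $r$ on to the bottom end of $\eta$. This turns $\alpha_r$ into $\alpha$ and does not affect $\alpha'_p$ or $\rho$. The inverse of (M3) now removes $r$ and the half twist.
\end{proof}

\section{Toric models}\label{toric}

Let $c(s)$ be a curve in $\mathbb{R}^2\setminus\{0\}$ with $\det(c,c')>0$. Then
$$\det(c,dx)=c_1\,dx_2-c_2\,dx_1$$
is a contact form for the structure \eqref{zeta}, with $z=\arg c(s)$. Its Reeb field is $c'/\det(c,c')$.

A \emph{ray} is a primitive vector $v\in\mathbb{Z}^2$ together with a choice of $\arg v\in\mathbb{R}$. Two rays $v,v'$ are \emph{consecutive} if $\det(v,v')=1$ and $0<\arg v'-\arg v<\pi$. By Farey subdivision, any finite increasing sequence of rays can be refined to a sequence of consecutive rays.

The torus $z=\arg v$ is foliated by Legendrian circles parallel to $v$. If a contact manifold ends at this torus, collapsing the circles gives its \emph{contact cut} \cite{L}. The torus becomes a transverse knot, which we call the \emph{core at $v$}. For $\arg v<\arg w$, let $W(v,w)$ be the closed contact manifold obtained by cutting $T^2\times[\arg v,\arg w]$ at both ends.

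Let $e$ be the ray $(1,0)$ with argument $0$. A transverse knot $K\subset X$ has a neighborhood isomorphic to the cut of $T^2\times(-\epsilon,0]$ at $e$. Such coordinates exist for every framing of $K$, and their germ is determined up to isotopy by the framing. Given a framing and a ray $w$ with $\arg w>0$, we can undo the cut, attach $T^2\times[0,\arg w]$, and cut at $w$. We denote the result by $X^w$ and the new core by $K^w$. Two cases are familiar.

\begin{itemize}
\item If $w=(1,0)$ with argument $2\pi$, this is the full Lutz twist.
\item If $e,w$ are consecutive, this is an integral inadmissible transverse surgery \cite{Co}. For brevity we call it \emph{drilling} $K$.
\end{itemize}

More generally, if $v,w$ are consecutive, then $X^w$ is obtained from $X^v$ by drilling $K^v$. Contact $(+1)$-surgery on a Legendrian knot is a drilling of its positive transverse push-off, performed within a neighborhood of the knot \cite{Co}.

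\begin{lemm}\label{glue}
\begin{enumerate}
\item Drilling a section of a pointed open book replaces its marked point by a boundary component. The new core is the new binding component, and the pages approach it along circles parallel to $e$. Every lift of the monodromy to the new page is obtained for some framing.
\item Suppose $(Y,\xi)$ is separated by a torus $T^2\times\{0\}$ with a neighborhood as in \eqref{zeta}. Let $(Y_1,K_1)$ and $(Y_2,K_2)$ be the contact cuts of the two sides, with their cores. If each $K_i$ is a section of a planar open book supporting $Y_i$, then $\xi$ is planar.
\end{enumerate}
\end{lemm}

\begin{proof}
Represent the monodromy by a map which is the identity near the marked point. The choices differ by twists about that point and correspond to the framings of the section. For each choice, the Thurston--Winkelnkemper construction gives an adapted contact form which near the section is $dx_2-s\,dx_1$ with $s\le0$, and the fibration there is $x_2$. This is the form of the curve $c(s)=(1,s)$.

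For (1), choose the framing so that $w=(0,1)$. Continue $c$ to the positive vertical axis, keeping $\det(c,c')>0$ and $c_2'>0$. The Reeb field remains positively transverse to the level sets of $x_2$. After the cut at $w$, these are pages with the new core as positively transverse boundary.

For (2), use on $K_1$ and $K_2$ the framings given by the coordinates on the torus. The form $dx_2-s\,dx_1$ is invariant under $(x_1,s)\mapsto(-x_1,-s)$. So the two adapted forms and the two fibrations fit together on $Y$. The page is the connected sum of the two pages at their marked points, and it is planar.
\end{proof}

We now describe some open books on the manifolds $W(v,w)$.

\begin{lemm}\label{fan}
Let $v_0,\dots,v_r$ be consecutive rays, $r\geq1$. Then $W(v_0,v_r)$ is supported by an open book with the following properties.
\begin{enumerate}
\item The page is a sphere with $r$ holes, and both cores are sections.
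\item Near the level of $v_k$ the fibration is $\det(v_k,x)$. For $0<k<r$, the page meets this level in a circle $C(v_k)$. When the circle is oriented by $v_k$, the higher levels lie on its left. There is one hole between the levels of $v_k$ and $v_{k+1}$.
\item Suppose $v_{k+1}-v_k$ is a constant vector $d$ for $i\le k<j$. On the part of the page between the levels of $v_i$ and $v_j$, away from these two levels, translation along $d$ trivializes the fibration. In this trivialization the monodromy is the product of one right-handed twist about each hole.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $c$ be the polygonal path through $v_0,\dots,v_r$, with its corners slightly rounded. Put $F_k(x)=\exp(2\pi i\det(v_k,x))$. Define $F=F_k$ near the level of $v_k$, including the rounded corner. Along the edge from $v_k$ to $v_{k+1}$, define
$$F=(1-\tau)F_k+\tau F_{k+1},$$
where $\tau$ increases from $0$ to $1$ and has positive derivative where it equals $1/2$. The function $F$ descends to the cuts. We claim that $\arg F$ is the required open book.

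Along this edge the Reeb field is $d=v_{k+1}-v_k$, and
$$\det(v_k,d)=\det(v_{k+1},d)=1.$$
So the Reeb flow is a free circle action which rotates $F$ once. The function $F$ vanishes transversely on the single orbit where $\tau=1/2$ and $\det(d,x)\equiv1/2$. Hence this part of a page is an annulus with one hole. At a rounded corner the Reeb field is a positive combination of the two adjacent edge vectors, so it still increases $\arg F_k$.

Near the level of $v_k$, the differential of the contact form takes the value $\det(v_k,c')>0$ on $(v_k,\partial_s)$. This gives the orientation statement in (2). It also shows that the binding circle, oriented as the boundary of the page, has class $v_{k+1}-v_k$. So it is positively transverse, and the open book supports the contact structure. At the two ends the page closes up with disks, which proves (1) and (2).

In (3), the return map of the Reeb flow is the identity. A counterclockwise loop around a hole has class $-d$ in $H_1(T^2)$, and a meridian of the binding has class $0$. So the meridian is a Reeb orbit plus one counterclockwise loop around the hole. Making the return map trivial along meridians therefore inserts one right-handed twist.
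\end{proof}

\section{Reducing the number of strands}\label{reduce}

A \emph{closed braid about} a transverse knot is a transverse link in a standard neighborhood of the knot which is positively transverse to the meridian disks. By radial contraction it can be brought arbitrarily $C^1$-close to the knot.

\begin{prop}\label{strands}
Let $\mu,f$ be consecutive rays, and let $w$ be a ray with $\arg w>\arg f+\pi$. In $W(\mu,w)$, let $K$ be the core at $w$ and let $T$ be any closed braid about the core at $\mu$. Then there is a planar supporting open book for which every component of $T\cup K$ is a section.
\end{prop}

We first fix some notation. Draw a planar page with one boundary component $B$ on the outside. Place marked points $Q=\{q_1,\dots,q_n\}$ from left to right in a \emph{lower row}, inside a disk $D$ just above the bottom of $B$. Join each of them to $B$ by a short vertical arc. Let $\sigma_1,\dots,\sigma_{n-1}$ be the standard positive half twists in $D$. For $J\subset Q$, let $t_J$ be the twist about the curve which encloses $J$ and passes above the other points. Thus $t_Q$ is the full twist.

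Place some small holes or subsurfaces in an \emph{upper row}. If $E$ is one of them, write $t_E$ for the twist around it. Write $t_{E\cup J}$ for the twist around the union of $E$ with the straight segments from $E$ to the points of $J$. Let $E_i$ be the map which pushes $q_i$ along its segment, once counterclockwise around $E$, and back. For a word $\gamma$ in the members of the upper row, let $\gamma_i$ be the corresponding product of pushes of $q_i$. We have the following relations.

\begin{itemize}
\item[(R1)] $E_iE'_j=E'_jE_i$ if $i<j$ and $E$ lies to the left of $E'$.
\item[(R2)] $\gamma_{i+1}\sigma_i=\sigma_i\gamma_i$, and $\gamma_j\sigma_i=\sigma_i\gamma_j$ for $j\ne i,i+1$.
\item[(R3)] $t_{E\cup J}=t_E\bigl(\prod_{q_j\in J}E_j\bigr)t_J$, where $j$ increases along the product.
\end{itemize}

In (R1) the supports are disjoint. The first part of (R2) holds because the right-hand point passes above the left-hand one in $\sigma_i$. Relation (R3) follows by induction from the lantern relation.

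Put
$$[E]=t_{E\cup Q}\,t_E^{-1}t_Q^{-1}=E_1\cdots E_n .$$
This map pushes $D$ around $E$, and it commutes with all braids in $D$. The first expression makes sense for any subsurface $E$ bounded by one curve and joined to $D$ by an arc. If $E$ lies to the right of $E'$ as seen from $D$, and $E\cup E'$ denotes their union along these arcs, then (R1) gives
\begin{equation}\label{mult}
[E\cup E']=(E_1E_1')\cdots(E_nE_n')=[E][E'].
\end{equation}

\begin{proof}[Proof of Proposition \ref{strands}]
\emph{Step 1: choosing the open book.}
Let $u=\mu+f$, regarded as a ray between $\mu$ and $f$. Linear curves of class $f$ are positively transverse at all levels between $\mu$ and $f$. Since $\det(\mu,f)=1$, they are transversely isotopic to the core at $\mu$, in the complement of $K$. So we may assume that $T$ is a closed braid about a linear curve $\ell$ of class $f$ at the level of $f+u$.

Let $b$ be its braid word on $n$ strands, read in the framing given by the level torus. After conjugation, the cycles of its permutation are intervals of $\{1,\dots,n\}$, and $b$ has the same permutation as
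$$\delta=\prod_{[i,j]}\sigma_{j-1}\sigma_{j-2}\cdots\sigma_i ,$$
where the product runs over these intervals. The pure braid group is generated by the $t_J$ with $|J|=2$. Their product in a suitable order is the central element $t_Q$. Thus each $t_Jt_Q^{-1}$ is a product of inverses of these generators, and we can write
\begin{equation}\label{garside}
b=t_Q^{\,m}\,\beta\,\delta,\qquad m\geq1,
\end{equation}
where $\beta$ is a product of elements $t_J^{-1}$ with $|J|=2$.

Put $M=mn+1$. Apply Lemma \ref{fan} to the consecutive rays
$$\mu,\ u,\ f+Mu,\ \dots,\ f+u,\ f,\ f-u,\ \dots,\ f-mu,\ -u,\ \dots,\ w .$$
Here $-u$ has argument $\arg u+\pi<\arg w$, and the last part is any subdivision. This is where the hypothesis on $w$ is used: it leaves room for arbitrarily large $m$ and $M$. The word $b$ does not depend on $m$ or $M$.

Let $Z$ be the part of the page along the straight edge from $f+Mu$ to $f-mu$. Its complement consists of a subsurface $G$ containing the marked point of $K$ and a subsurface $G'$ at the other end. We name the holes of $Z$ as follows.
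\begin{itemize}
\item $B$ is the hole between $C(f+u)$ and $C(f)$.
\item $H^1,\dots,H^m$ are the holes at levels higher than $C(f)$.
\item $H^{k,j}$, for $1\le k\le m$ and $1\le j\le n$, are the holes at levels lower than $C(f+u)$.
\end{itemize}
Before $T$ is marked, the monodromy is $\varphi_0t_B$, where $\varphi_0$ is the product of a map supported in $G\cup G'$ and the boundary twists about all $H^k$ and $H^{k,j}$.

\smallskip
\emph{Step 2: the pointed monodromy.}
Let $E$ and $E^+$ be the parts of the page on the left of $C(f)$ and $C(f+u)$ respectively. Thus $E^+=B\cup E$. The fibration over $Z$ is trivialized by translation along $-u$, and $f=-u+(f+u)$. So $\ell$ is a point travelling once along $C(f+u)$, with $E^+$ on its left. With the torus framing, a small disk $D$ about this point moves by $t_{E^+\cup Q}t_{E^+}^{-1}=[E^+]t_Q$.

Choose arcs from $D$ to $B$ and $E$ so that $[E^+]=[B][E]$, as in \eqref{mult}. The monodromy for $T\cup K$ is then
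$$\varphi_0\,t_B\,[B][E]\,t_Q\,b=\varphi_0\,t_{B\cup Q}\,[E]\,b .$$
Draw the page with $B$ outside and $D$ next to it. Then $t_{B\cup Q}$ is the identity near $D$ and near the $n$ vertical arcs. Arrange the upper row in the order
$$H^1,H^{1,1},\dots,H^{1,n},\quad\dots,\quad H^m,H^{m,1},\dots,H^{m,n},\quad G,\quad G' .$$
By the classification of surfaces, we can do this so that $E$ is the union of $G,H^m,\dots,H^1$ along straight arcs towards $D$. By \eqref{mult} and \eqref{garside}, the monodromy is
\begin{equation}\label{start}
\varphi_0\,t_{B\cup Q}\,[G]\,\bigl([H^m]t_Q\bigr)\cdots\bigl([H^1]t_Q\bigr)\,\beta\,\delta .
\end{equation}

\smallskip
\emph{Step 3: removing the positive full twists.}
Fix $k$. Boundary twists are central, so we may move the twists about $H^k,H^{k,1},\dots,H^{k,n}$ out of $\varphi_0$ and next to $[H^k]t_Q$. Together they form
$$t_{H^k\cup Q}\;t_{H^{k,1}}\cdots t_{H^{k,n}} .$$
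We apply Lemma \ref{transfer} for $j=n,n-1,\dots,1$ in turn, with the following data.
\begin{itemize}
\item $\eta$ runs from $H^k$ to $H^{k,j}$, just below the holes between them.
\item $\alpha$ is the curve around $H^k\cup\{q_1,\dots,q_{j-1}\}$.
\item $\alpha'$ is the curve around $H^{k,j}$.
\item $p=q_j$, and $a$ is a straight segment to $q_j$ from a point of $\eta$ near $H^{k,j}$.
\end{itemize}
Then $\alpha_p$ is the curve around $H^k\cup\{q_1,\dots,q_j\}$, and $\alpha'_p$ is the curve around $H^{k,j}\cup\{q_j\}$.

Every other factor of the monodromy is the identity near $\eta$. Indeed, it is supported in $D$, near $B\cup D$, in $G\cup G'$, near some other hole, or along segments which reach the upper row outside the interval from $H^k$ to $H^{k,j}$. So the lemma applies at each stage. After $n$ applications the product has become
$$t_{H^k}\prod_{j=1}^n t_{H^{k,j}\cup\{q_j\}}
=t_{H^k}\Bigl(\prod_{j=1}^n t_{H^{k,j}}\Bigr)\,H^{k,1}_1H^{k,2}_2\cdots H^{k,n}_n .$$
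Return the boundary twists to $\varphi_0$, and repeat for every $k$. We find that \eqref{start} is equivalent to
\begin{equation}\label{middle}
\varphi_0\,t_{B\cup Q}\,(G_1\cdots G_n)\,(H^{m,1}_1\cdots H^{m,n}_n)\cdots(H^{1,1}_1\cdots H^{1,n}_n)\,\beta\,\delta .
\end{equation}

\smallskip
\emph{Step 4: removing $\beta$.}
Let $t_J^{-1}$ be the first factor of $\beta$, with $J=\{q_i,q_j\}$ and $i<j$. Attach a $1$-handle with both feet on $B$, and draw the new hole $N$ at the left end of the upper row. The page remains planar. The curve around $N\cup J$ crosses the cocore once, so by (M2) we may insert $t_{N\cup J}$ just before $t_J^{-1}$. By (R3),
$$t_{N\cup J}\,t_J^{-1}=t_N\,N_iN_j .$$
Move $t_N$ to the front. Treat the remaining factors of $\beta$ in order, placing each new hole to the left of all the earlier ones.

\smallskip
\emph{Step 5: removing the strands.}
The monodromy now consists of a map $\varphi_1$ which is the identity near $D$ and the vertical arcs, then a sequence of blocks of pushes, and then $\delta$. Within each block the indices of the points increase. The members of the upper row used in a later block lie to the left of those used in an earlier block. By (R1), a push of $q_i$ therefore commutes with every push of $q_j$ in an earlier block when $i<j$. So we can collect the pushes of each point, and the monodromy is
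$$\varphi_1\,\gamma^1_1\gamma^2_2\cdots\gamma^n_n\,\delta$$
for some words $\gamma^1,\dots,\gamma^n$. By (R2) this is
$$\varphi_1\prod_{[i,j]}\bigl(\gamma^i_i\cdots\gamma^j_j\,\sigma_{j-1}\cdots\sigma_i\bigr),$$
with the intervals in increasing order.

If $j>i$, replace $\gamma^j_j\sigma_{j-1}$ by $\sigma_{j-1}\gamma^j_{j-1}$. Now every factor except $\sigma_{j-1}$ is the identity near the vertical arc of $q_j$. The inverse of (M3) removes $q_j$ and $\sigma_{j-1}$. What remains has the same form, with $\gamma^{j-1}$ replaced by $\gamma^{j-1}\gamma^j$. Continue until each interval has one point. Every component of $T$ is then a section. The page is planar, and $K$ has been a section throughout.
\end{proof}

\section{Main theorem}\label{proofs}

We next show that less than half a Lutz twist brings an arbitrary transverse knot into the situation of Proposition \ref{strands}.

\begin{prop}\label{present}
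Let $K$ be a framed transverse knot in a closed contact $3$-manifold $X$. There are consecutive rays $\mu,f$ with $0<\arg\mu<\arg f<\pi$ which have the following property. For every ray $w$ with $\arg w\geq\arg f$, the manifold $X^w$ is obtained from $W(\mu,w)$ by drilling the components of a closed braid about the core at $\mu$, and $K^w$ is the core at $w$.
\end{prop}

\begin{proof}
Passing from $(X,K)$ to $(X^w,K^w)$ commutes with drilling a link disjoint from $K$. We use this repeatedly, carrying the framing of $K$ along.

\smallskip
\emph{Step 1: reduction to a Brieskorn sphere.}
Every transverse knot is a binding component of some supporting open book \cite{BEV}. Choose one for $K$ and cap off all the other boundary components. We get an open book $(\Sigma,\varphi)$ of some genus $g$ with connected binding $K$, supporting a contact manifold $\widehat X$. By Lemma \ref{glue}(1), $X$ is obtained from $\widehat X$ by drilling some sections.

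Let $q=2g+1$, and let $\psi$ be the monodromy of the $(2,q)$ torus knot. Then $\psi^{2q}=t_{\partial\Sigma}$. If $g\geq1$, the boundary twist has a factorization into right-handed nonseparating twists which contains any prescribed nonseparating twist. Hence, for $\nu$ large and $r=2q\nu+1$, the mapping class $\varphi^{-1}\psi^r$ is a product of right-handed nonseparating twists. If $g=0$, it is the empty product.

The open book $(\Sigma,\psi^r)$ is the Milnor open book of the coordinate $z_3$ on the link $X'$ of
$$z_1^2+z_2^q+z_3^r=0 .$$
It supports the canonical contact structure \cite{CNP}. Thus $(X',K)$ is obtained from $(\widehat X,K)$ by Legendrian surgery on curves in pages, which we take disjoint from the sections. Legendrian surgery is undone by contact $(+1)$-surgery \cite{DG}, and that is a drilling. We conclude that $(X,K)$ is obtained from $(X',K)$ by drilling a transverse link $T_0$ disjoint from $K$.

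\smallskip
\emph{Step 2: a planar open book on $(X')^\mu$.}
The weighted circle action on $X'$ preserves the contact structure and is positively transverse to it. The knot $K$ is an orbit. The complement of $K$ is Seifert fibered over a disk, with exceptional multiplicities $2$ and $q$, where $q=1$ is allowed.

Choose the toric coordinates near $K$ equivariantly. The action is then translation along a primitive vector $f$. Transversality gives $\det(e,f)>0$, so we may regard $f$ as a ray with $0<\arg f<\pi$. Choose a ray $\mu$ with $\arg\mu>0$ such that $\mu,f$ are consecutive. We may replace $\mu$ by $\mu+f$ as often as we like.

The action extends to $(X')^\mu$. It is still positively transverse, because $\arg\mu<\arg f$. The core $K^\mu$ is a regular orbit, because $\det(\mu,f)=1$. So $(X')^\mu$ is Seifert fibered over the sphere with at most two exceptional orbits, and it is a union of two invariant solid tori. The transverse invariant contact structure forces its Euler number to be negative. It follows that $(X')^\mu$ is equivariantly diffeomorphic, preserving orientation, to
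$$W\bigl((2,a),(q,a')\bigr),\qquad a/2<a'/q .$$
Here both rays have argument in $(-\pi/2,\pi/2)$, and the action is translation along $(0,1)$. The absolute value of the Euler number is $a'/q-a/2$. It grows by $1$ when $\mu$ is replaced by $\mu+f$, so we may assume that it exceeds $1$. Then some ray $(1,j)$ lies strictly between $(2,a)$ and $(q,a')$. We may also assume that the diffeomorphism takes $K^\mu$ to an orbit at the level of $(1,j)$.

Normalize the two invariant contact forms to equal $1$ on the generator of the action. Their differentials descend to positive area forms on the base. So all their convex combinations are contact forms for which $K^\mu$ is transverse. By Gray stability and isotopy extension, the two pairs are contactomorphic.

Apply Lemma \ref{fan} to a sequence of consecutive rays containing $(1,j)$. Since $\det((1,j),(0,1))=1$, we obtain a planar open book on $(X')^\mu$ for which $K^\mu$ is a section.

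\smallskip
\emph{Step 3: capping off.}
By Theorem \ref{alex}, we can make $T_0$ a braid in this open book while keeping $K^\mu$ a section. Drill $K^\mu$ using the ray $f$. By Lemma \ref{glue}(1), we get a planar open book on $(X')^f$ in which $T_0$ is a braid and $K^f$ is a binding component. The pages approach $K^f$ along circles parallel to $\mu$.

Cap off every other boundary component with a disk containing one marked point. The page is now a disk, so the manifold is the standard $3$-sphere and $K^f$ is the standard unknot. Its meridian is $f$ and its Seifert longitude is $\mu$, up to sign. Thus the sphere is $W(\mu,f)$, compatibly with the coordinates near the core at $f$.

The link $T_0$ and the new sections form a braid $T$ in the disk open book. We can represent it as a closed braid about the core at $\mu$. By Lemma \ref{glue}(1), drilling the new sections returns $(X')^f$ with $T_0$ and $K^f$. Drilling $T_0$ as well gives $(X^f,K^f)$. Extending the toric end from $f$ to $w$ completes the proof.
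\end{proof}

\begin{proof}[Proof of Theorem \ref{lutz}]
Let $w=(1,0)$ with argument $2\pi$, so that $X^w$ is the full Lutz twist along $K$. Take $\mu$, $f$ and the closed braid $T\subset W(\mu,w)$ from Proposition \ref{present}. Since $\arg f<\pi$, we have $\arg w>\arg f+\pi$. Proposition \ref{strands} gives a planar open book on $W(\mu,w)$ for which the core at $w$ and all components of $T$ are sections. By Lemma \ref{glue}(1), drilling $T$ with any framings only adds holes to the page. Hence $X^w$ has a planar supporting open book with $K^w$ as a section.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write
$$Y=M_1\cup\bigl(T^2\times[0,4\pi]\bigr)\cup M_2 .$$
The model \eqref{zeta} extends slightly into $M_1$ and $M_2$, since the characteristic foliation of a surface determines the contact structure near it. Let $(X_i,K_i)$ be the contact cut of $M_i$ with its core.

Split $Y$ along the torus $z=2\pi$. The contact cut of the first side is the full Lutz twist of $X_1$ along $K_1$, and its core is the core of the Lutz tube. The map $(x_1,x_2,z)\mapsto(-x_1,x_2,4\pi-z)$ preserves the form in \eqref{zeta}, so the same holds for the second side and $(X_2,K_2)$. By Theorem \ref{lutz}, both cores are sections of planar open books. By Lemma \ref{glue}(2), $\xi$ is planar.
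\end{proof}

\section{Applications and examples}\label{apps}

The Giroux torsion of a contact manifold is the supremum of its torsion along all tori. We use the following two results.

\begin{theo}[Colin--Giroux--Honda \cite{CGH}]\label{cgh}
For every closed oriented $3$-manifold and every integer $n$, there are only finitely many tight contact structures with Giroux torsion at most $n$, up to contactomorphism.
\end{theo}

\begin{theo}[Colin \cite{C2}, Honda--Kazez--Mati\'c \cite{HKM}]\label{hkm}
A closed oriented irreducible $3$-manifold containing an incompressible torus carries infinitely many universally tight contact structures, up to contactomorphism.
\end{theo}

\begin{proof}[Proof of Theorem \ref{finite}]
A non-planar contact structure is tight by Theorem \ref{etn}. If every torus separates, its Giroux torsion is at most $1$ by Theorem \ref{main}. Now apply Theorem \ref{cgh}. In a rational homology sphere every torus separates.
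\end{proof}

The same argument shows that, on any closed oriented $3$-manifold, all but finitely many non-planar contact structures have Giroux torsion along a nonseparating torus.

\begin{exam}\label{plumbed}
Take the plumbing tree with two adjacent vertices of weight $-3$, each of which carries one leaf of weight $-2$ and one leaf of weight $-3$. It is negative definite, so its boundary $Y_0$ is a rational homology sphere. The manifold $Y_0$ is the union of two Seifert pieces, each fibered over a disk with two exceptional fibers. So it is irreducible and contains an incompressible torus. By Theorems \ref{hkm} and \ref{cgh}, it carries infinitely many universally tight contact structures with Giroux torsion at least $2$. By Theorem \ref{main}, all of these are planar.
\end{exam}

\begin{proof}[Proof of Theorem \ref{sum}]
Let $\xi_0$ be one of the contact structures of Example \ref{plumbed}. Form the connected sum with $(Y,\xi)$ outside an embedded copy of $T^2\times[0,4\pi]$. The torus still separates, so the sum is planar by Theorem \ref{main}. If $\xi$ is tight, then the sum is tight by Colin's theorem \cite{C1}.
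\end{proof}

\begin{exam}\label{torus}
Let $\xi_n$ be the contact structure induced by \eqref{zeta} on $T^3=T^2\times\mathbb{R}/2\pi n\mathbb{Z}$. These structures are pairwise non-contactomorphic and weakly fillable \cite{G2}, and $\xi_n$ has Giroux torsion at least $n-1$ along a nonseparating torus. For $n\geq2$ they are not strongly fillable \cite{El}, so they are not planar by \cite{NW}. Thus no amount of torsion along a nonseparating torus implies planarity, and $T^3$ carries infinitely many non-planar contact structures.
\end{exam}

\end{document}
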